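# A reverse Wegner estimate and the Coulomb gap for electron glasses with random offset charges

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ground state of the lattice Coulomb glass with uniformly distributed offset charges. In three dimensions we prove that the single-particle density of states at distance $\varepsilon$ from the Fermi level lies between $\exp(-C/\varepsilon)$ and $\exp(-\varepsilon^{-a})$, with $a>0$. The Coulomb gap is therefore deeper than any power law, as Efros predicted in 1976. The exponent $a$ tends to one at large charging energy. In two dimensions we prove the linear Efros–Shklovskii bound, up to a factor which grows more slowly than every iterated logarithm. The three-dimensional bounds both follow from a reverse Wegner estimate for charges and dipoles.

## 1. Introduction

Coulomb repulsion between localised electrons depletes the density of states $g(\varepsilon)$ near the Fermi level. Efros and Shklovskii [ES] argued that $g(\varepsilon)\lesssim\varepsilon^{d-1}$ in dimensions $d=2,3$, because an occupied and an empty level within $\varepsilon$ of the Fermi level must be at distance at least $1/(2\varepsilon)$. This constraint does not prevent levels of the *same* kind from clustering, so it does not prove the bound. Such clustering is seen numerically [DLR].

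For $d=3$ even the expected answer is disputed. Efros [E] predicted that the polarisation of short electron–hole pairs leads to a law of the form $\exp(-c\varepsilon^{-1/2})$. Baranovskii, Shklovskii and Efros [BSE] revised it to $\exp(-c/\varepsilon)$, with a logarithmic correction in the exponent. Mean-field theory [MP] gives $\varepsilon^2$ instead, and simulations have found power laws with exponents between two and three [MRD, GP]. See [ESS, MW] for discussion. We know of no earlier proof of the Efros–Shklovskii bound or of any of these laws.

We treat the Coulomb glass with random offset charges, which is the standard model for granular metals and arrays of quantum dots [ZS, CSS]. Theorem 2.1 decides the three-dimensional question for this model in favour of decay faster than every power. At large charging energy it also excludes the exponent $1/2$ and approaches the exponent $1$ of [BSE]. Theorem 2.2 proves the two-dimensional bound with the predicted exponent.

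Our strategy resembles that of the lower bound on the density of states of random Schrödinger operators by Dietlein, Gebert, Hislop, Klein and Müller [DGHKM], which builds on [W, HM]. They confine the couplings in a block to a small window and sweep one collective coordinate. Their key step bounds the reaction of the exterior, an averaged spectral shift function, by the area of a surface. In our model an excitation acts at all distances, and we apply an area bound to a whole family of surfaces around it. The result is the reverse Wegner estimate of Theorem 2.4. For single charges it gives the lower bound on $g$. For dipoles it gives the *upper* bound, because a charge can have low energy only if it fails to polarise the dipoles around it.

## 2. Model and results

Let $d\in\{2,3\}$ and $\Lambda:=(\mathbb Z/L\mathbb Z)^d$. For a symmetric matrix $A$ we write $A[m]:=\langle m,Am\rangle$. The energy of a configuration $n\in\mathbb Z^\Lambda$ is
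$$H_q(n):=\tfrac12\,G[n-q].$$
We assume the following throughout.

**(G)** Let $G_\infty(x):=1/|x|$ for $x\in\mathbb Z^d\setminus\{0\}$ and $G_\infty(0):=U\ge2$, and let $\hat G$ be the Fourier series of this kernel. The matrix $G$ is translation invariant. Its eigenvalue is $\hat G(k)$ at each wave vector $k\neq0$ of the torus, and $L^{d-1}$ at $k=0$.

**(Q)** The offset charges $q_x$ are independent and uniformly distributed on $[0,1]$.

Thus $G$ is the Ewald periodisation of the Coulomb interaction, and the sample has capacitance $L$. The constant $U$ is the inverse capacitance of a spherical grain of radius $1/U$, so $U\ge2$ says that the grains do not overlap. The matrix $G$ is positive definite by Lemma A.1.

The ground state $n=n(q)$ is almost surely unique. Its excitation energies are
$$E(m):=H_q(n+m)-H_q(n)\ge0,\qquad m\in\mathbb Z^\Lambda,$$
and they satisfy
$$E(m+m')=E(m)+E(m')+\langle m,Gm'\rangle.\tag{2.1}$$
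The *single-particle density of states* $g_L$ is the probability density of the addition energy $E(\delta_0)$. The removal energy $E(-\delta_0)$ has the same law.

The letter $K$ denotes absolute constants, while $C,c>0$ may depend on $U$. "For large $L$" means for all $L$ above a threshold which may depend on every other parameter. We identify finitely supported functions on $\mathbb Z^d$ with functions on $\Lambda$.

### 2.1. Bounds on the density of states

**Theorem 2.1.** *Assume (G), (Q) and $d=3$. There are absolute constants $a_0,K>0$ and constants $C,\varepsilon_0>0$ such that, for $0<\varepsilon\le\varepsilon_0$ and large $L$,*
$$\exp(-C/\varepsilon)\le g_L(\varepsilon)\le\exp(-\varepsilon^{-a}),\qquad a:=\max\{a_0,\,1-KU^{-1/2}\}.$$

Let $\log^*x$ be the number of times $\log_2$ must be applied to $x$ to reach a value below $2$.

**Theorem 2.2.** *Assume (G), (Q) and $d=2$. There is an absolute constant $K$ such that, for $0<\varepsilon\le1/4$ and large $L$,*
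$$g_L(\varepsilon)\le K^{\log^*(1/\varepsilon)}\,\varepsilon.$$

**Remarks 2.3.**

(i) Adding a term $\sum_x\phi_xn_x$, with $\phi$ independent of $q$, only translates $q$ and does not change the law of the excitation energies. Both theorems therefore hold with any chemical potential and any additional random site energies.

(ii) The proofs rely on (Q). They do not cover the lattice model of [E], in which $n_x\in\{0,1\}$ and only the site energies are random. For fixed $U$, the exact exponent in Theorem 2.1 remains undetermined.

### 2.2. A reverse Wegner estimate

Let $d=3$, and let $p:=\delta_{e_1}-\delta_0$ be the elementary dipole. We define
$$M(\varepsilon):=-\log\mathbb P\big(E(m)+(Gm)_0\ge-\varepsilon\ \text{ for all }m\in\mathbb Z^\Lambda\big).$$
The event says that the system can gain at most $\varepsilon$ by relaxing after a charge is added at the origin. Since $E(m+\delta_0)\ge0$, the identity (2.1) gives
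$$\mathbb P\big(E(\delta_0)\le\varepsilon\big)\le e^{-M(\varepsilon)}.\tag{2.2}$$

**Theorem 2.4.** *Assume (G), (Q) and $d=3$. There are an absolute constant $K_1$ and constants $C_1,C,c,R_0>0$ with the following property. Set $\kappa:=K_1U^{-1/2}$. For $R_0\le\rho\le R$, $0<\varepsilon\le1$ and large $L$,*
$$\mathbb P\big(E(\delta_0)<C_1R^{-1}\big)\ge e^{-CR},\tag{2.3}$$
$$\mathbb P\big(E(p)<C_1R^{-3}\big)\ge cR^{-3}R^{-\kappa},\tag{2.4}$$
$$\mathbb P\big(E(p)<C_1R^{-3}\big)\ge cR^{-3}\rho^{-\kappa}\exp\Big(-C\,\frac{M(\varepsilon)+\varepsilon R^3}{\rho}\Big).\tag{2.5}$$

**Remark 2.5.** For large $U$, the bound (2.4) supplies enough soft dipoles to prove Theorem 2.1. For general $U$ we use (2.5): if $M(\varepsilon)$ were small, soft dipoles would be abundant, and they would force $M(\varepsilon)$ to be large.

Section 3 deduces Theorem 2.1 from Theorem 2.4 and proves Theorem 2.2. Section 4 proves Theorem 2.4. Estimates on the Coulomb kernel are collected in the Appendix.

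## 3. Proofs of Theorems 2.1 and 2.2

### 3.1. Passing to the Voronoi cell

With $\Phi:=G(n-q)$ we have $E(m)=\frac12G[m]+\langle m,\Phi\rangle$. For a positive definite matrix $G'$ put
$$\mathcal V(G'):=\{\Phi\in\mathbb R^\Lambda:\ \tfrac12G'[m]+\langle m,\Phi\rangle\ge0\text{ for all }m\in\mathbb Z^\Lambda\}.$$
This is a symmetric convex polytope whose translates by $G'\mathbb Z^\Lambda$ tile $\mathbb R^\Lambda$. Hence its volume is $\det G'$. By (Q), the vector $\Phi$ is uniformly distributed on $\mathcal V:=\mathcal V(G)$.

We take $g_L(\varepsilon)$ to be the normalised volume of the section $\{E(\delta_0)=\varepsilon\}$ of $\mathcal V$. By symmetry and the Brunn–Minkowski inequality, $g_L$ is non-decreasing on $[0,G_{00}/2]$. For $\varepsilon\le1/4$ and large $L$ it follows that
$$\mathbb P\big(E(\delta_0)\le\varepsilon\big)\le\varepsilon\,g_L(\varepsilon)\le\mathbb P\big(E(\delta_0)\le2\varepsilon\big).\tag{3.1}$$

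For $b:\mathbb Z^\Lambda\to[0,\infty)$ we define
$$\mathcal I(b):=-\log\mathbb P\big(E(m)\ge b(m)\text{ for all }m\big).$$

**Lemma 3.1.** *The functional $\mathcal I$ is convex and $\mathcal I(0)=0$. If $0\le A<G$, then*
$$\mathcal I\big(\tfrac12A[\,\cdot\,]\big)=-\log\det(1-G^{-1}A).\tag{3.2}$$

*Proof.* Let $\mathcal V_b\subset\mathcal V$ be the set where $E\ge b$. Since $E(m)$ is affine in $\Phi$, we have $t\mathcal V_b+(1-t)\mathcal V_{b'}\subset\mathcal V_{tb+(1-t)b'}$. Convexity follows from the Brunn–Minkowski inequality $|tX+(1-t)Y|\ge|X|^t|Y|^{1-t}$. For $b=\frac12A[\,\cdot\,]$ we have $\mathcal V_b=\mathcal V(G-A)$, which has volume $\det(G-A)$. ∎

The next lemma plays the role of the Wegner and Minami estimates [W, M].

**Lemma 3.2.** *Let $k\le3$ and $f_1,\dots,f_k\in\mathbb R^\Lambda$. The probability that there exist $m_1,\dots,m_k\in\mathbb Z^\Lambda$ with $E(m_j)\le\varepsilon$ and $\langle f_i,m_j\rangle=\delta_{ij}$ is at most $K\varepsilon^k\prod_iG^{-1}[f_i]$.*

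*Proof.* We may assume that the $f_i$ are linearly independent. For $s\in\mathbb R^k$ let $n(s)$ be a ground state for the offset charges $q+\sum_is_iG^{-1}f_i$. Call $s$ *bad* if the event in question occurs for these charges. By (Q), the probability that $s$ is bad does not depend on $s$.

Put $N(n):=(\langle f_i,n\rangle)_{i\le k}$ and $F(s):=\max_n\{s\cdot N(n)-H_q(n)\}$. The maximum is attained at $n(s)$. If $s$ is bad, then
$$F(s')\ge F(s)-\varepsilon+z\cdot(s'-s)\qquad\text{for all }s'\tag{3.3}$$
for $z=N(n(s))$ and for $z=N(n(s))+e_j$, $j\le k$. Hence (3.3) holds for all $z$ in the simplex spanned by these points. This simplex contains a ball with some centre $z(s)$ and with radius $2\alpha$, where $\alpha>0$ is absolute.

Let $s$ and $s'$ both be bad. We add (3.3) to the same inequality with $s$ and $s'$ exchanged, and optimise over the two balls. This gives
$$\big(4\alpha-|z(s)-z(s')|\big)\,|s-s'|\le2\varepsilon.$$
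So the bad $s$ for which $z(s)$ lies in a given cube of diameter $2\alpha$ form a set of diameter at most $\varepsilon/\alpha$.

Since $\mathcal V$ is bounded, $z(s)=Ts+O(1)$ uniformly in $s$ and $q$, where $T_{ij}:=\langle f_i,G^{-1}f_j\rangle$. The bad points of $[0,t]^k$ therefore have measure at most $K\varepsilon^k\big(t^k\det T+O(t^{k-1})\big)$. Take expectations, divide by $t^k$ and let $t\to\infty$. The claim follows from $\det T\le\prod_iT_{ii}$. ∎

### 3.2. Polarising the dipoles

**Lemma 3.3.** *Let $d=3$. There is $c_2>0$ such that the following holds for all sufficiently large $R$ and large $L$. If $0<w\le1$ and*
$$\mathbb P\big(E(p)<C_1R^{-3}\big)\ge wR^{-3},\qquad\varepsilon\le\frac{c_2w^2}{R\log R},$$
*then $M(\varepsilon)\ge c_2w^2R$.*

*Proof.* Let $Y:=[R,2R]^3\cap\mathbb Z^3$, $p_y:=\delta_{y+e_1}-\delta_y$, $t:=C_1R^{-3}$ and $\tau:=R^{-2}/100$. For large $R$ we have $t\le\tau$. By Lemma A.1(ii), distinct $y,y'\in Y$ satisfy
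$$(Gp_y)_0\le-2\tau,\qquad|\langle p_y,Gp_{y'}\rangle|\le K|y-y'|^{-3}.\tag{3.4}$$
Call $y\in Y$ *active* if $E(p_y)<\tau$.

Fix $Y'\subset Y$ with $|Y'|\ge|Y|/2$, and let $Z$ count the $y\in Y'$ with $E(p_y)<t$. By hypothesis, $\mathbb EZ\ge cw$. Any two distinct $p_y$ have a dual pair of vectors of Euclidean norm at most one, and $G^{-1}\le4$. Lemma 3.2 thus gives
$$\mathbb EZ^2\le K\big(|Y|t+|Y|^2t^2\big)\le C.$$
By the Cauchy–Schwarz inequality, $\mathbb P(Z>0)\ge cw^2$. Let $b$ be the indicator function of $\{p_y:y\in Y'\}$. Convexity of $\mathcal I$ yields
$$-\log\mathbb P(\text{no point of }Y'\text{ is active})=\mathcal I(\tau b)\ge\frac\tau t\,\mathcal I(tb)\ge\frac\tau t\,\mathbb P(Z>0)\ge c_3w^2R.\tag{3.5}$$

Put $s:=(KR^2\log R)^{1/3}$. If this $K$ is large enough, (3.4) implies for every $s$-separated set $X\subset Y$ that
$$\sum_{y'\in X\setminus\{y\}}|\langle p_y,Gp_{y'}\rangle|\le\tau/2\qquad\text{for all }y\in X.\tag{3.6}$$
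Put $k:=\lfloor c_4w^2R/\log R\rfloor$. We choose $c_4$ so small that any $k$ balls of radius $s$ cover at most half of $Y$, and that $(|Y|+1)^k\le e^{c_3w^2R/2}$.

Let $X$ be a maximal $s$-separated set of active points. If $|X|\le k$, then no point outside the balls of radius $s$ around $X$ is active. By (3.5) and a union bound over the possible sets $X$,
$$\mathbb P(|X|\le k)\le e^{-c_3w^2R/2}.$$
If $|X|>k$, we take $m:=\sum_{y\in X}p_y$. By (2.1), (3.4) and (3.6),
$$E(m)+(Gm)_0\le|X|\big(\tau+\tfrac\tau2-2\tau\big)<-\frac{c_4w^2}{200R\log R}\le-\varepsilon,$$
provided $c_2\le c_4/200$. Hence the event defining $M(\varepsilon)$ implies $|X|\le k$. Taking also $c_2\le c_3/2$ proves the lemma. ∎

*Proof of Theorem 2.1.* The lower bound follows from (3.1) and (2.3) with $R=C_1/\varepsilon$. By (2.2) and (3.1), we have $g_L(\varepsilon)\le\varepsilon^{-1}e^{-M(2\varepsilon)}$. It remains to bound $M(\varepsilon)$ from below for small $\varepsilon$.

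First let $U\ge2$ be arbitrary. Set $R:=\varepsilon^{-1/3}$ and $\rho:=R^{1/(2+2\kappa)}$, and suppose that $M(\varepsilon)\le\rho$. Then (2.5) gives the first hypothesis of Lemma 3.3 with $w=c\rho^{-\kappa}$, so that $w^2R=c^2\rho^2$. The second hypothesis holds for small $\varepsilon$ because $\varepsilon=R^{-3}$. The lemma yields $M(\varepsilon)\ge c_2c^2\rho^2>\rho$, a contradiction. Therefore
$$M(\varepsilon)\ge\varepsilon^{-1/(6+6\kappa)},$$
and we may take $a_0:=1/(7+6K_1)$.

Now suppose that $\kappa<1/5$, and set $R:=\varepsilon^{-1/(1+3\kappa)}$. By (2.4), Lemma 3.3 applies with $w=cR^{-\kappa}$ when $\varepsilon$ is small. It gives
$$M(\varepsilon)\ge c\,\varepsilon^{-(1-2\kappa)/(1+3\kappa)}.$$
This exponent is strictly larger than $1-5\kappa=1-5K_1U^{-1/2}$. ∎

### 3.3. Counting clusters in two dimensions

*Proof of Theorem 2.2.* In this proof distances are taken in the maximum norm on $\Lambda$. Choose $J$ with $2^J\le1/\varepsilon<2^{J+1}$. Let $S_0:=\{x:E(\delta_x)\le\varepsilon\}$. Recursively, let $S_{j+1}$ be a maximal subset of $S_j$ with mutual distances at least $2^{j+1}$. Every point of $S_0$ lies within distance $2^{j+1}$ of $S_j$. We put
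$$u_j:=(\varepsilon L)^{-2}\,\mathbb E|S_j|.$$
Then $u_J\le K$. By (3.1) and translation invariance, it suffices to bound $u_0$.

Fix $i<h\le J$. A point $x\in S_j\setminus S_{j+1}$ with $i\le j<h$ is said to have level $j$. It has a partner $y\in S_0$ with $2^j\le|x-y|<2^{j+1}$. Call $x$ *attached* if some $z\in S_0$ satisfies $2^{j+3}\le|x-z|\le2^{h+4}$, and *isolated* otherwise.

To count the attached points of level $j$, cover $\Lambda$ with bounded overlap by at most $K(L/2^j)^2$ equal squares of diameter less than $2^{j-2}$. These are single sites if $j\le2$. Each square contains at most one point of $S_j$. Given the square $Q\ni x$, there are at most $K$ choices for the square $Q'\ni y$. Define
$$f_1:=\big(1-2^{1-j}\operatorname{dist}(\cdot,Q)\big)_+,\qquad f_2:=\big(1-2^{1-j}\operatorname{dist}(\cdot,Q')\big)_+,$$
$$f_3:=\min\big\{1,\big(2-2^{-h-4}\operatorname{dist}(\cdot,Q)\big)_+\big\}-f_1-f_2.$$
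These functions depend only on $Q$ and $Q'$, and they are dual to $\delta_x,\delta_y,\delta_z$. By Lemma A.1, we have $G^{-1}[f_1],G^{-1}[f_2]\le K2^j$ and $G^{-1}[f_3]\le K2^h$. Lemma 3.2 bounds the expected number of attached points of level $j$ by
$$K(L/2^j)^2\,\varepsilon^32^{2j+h}\le K(\varepsilon L)^2\,2^{h-J}.$$

Next, assign to each isolated point an element of $S_h$ within distance $2^{h+1}$. Among the points assigned to one element, let $x$ have the smallest level $j$. The others belong to $S_j$ and lie within distance $2^{h+2}$ of $x$. As $x$ is isolated, they lie within distance $2^{j+3}$ of it. So there are at most $K$ of them.

Together, the two counts give
$$u_i\le Ku_h+K(h-i)2^{h-J}.$$
We choose $h$ by $J-h=\lceil\log_2(J-i)\rceil$ and obtain $u_i\le K(u_h+1)$. Starting from $i=0$, we reach $J$ after at most $K+\log^*J$ such steps. Hence $u_0\le K^{\log^*(1/\varepsilon)}$. ∎

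## 4. Proof of Theorem 2.4

We treat two cases together: the charge $\xi=\delta_0$, for which we set $j=1$, and the dipole $\xi=p$, for which we set $j=2$. Put
$$V:=G_\infty*\xi,\qquad\beta:=G_\infty[\xi]\in\{U,\,2U-2\},\qquad\eta:=10^{-4}/U.$$
Let $B_r:=\{x:|x|\le r\}$. Fix a smooth function $\zeta:\mathbb R^3\to[0,1]$ which equals one for $|x|\le1/2$ and vanishes for $|x|\ge1$, and let $\zeta_r:=\zeta(\cdot/r)$. For $|x|\ge2$, the functions $\zeta_rV$ are restrictions of smooth functions with
$$|\partial^\alpha(\zeta_rV)(x)|\le K|x|^{-j-|\alpha|},\qquad|\alpha|\le2.\tag{4.1}$$

We will shift $\Phi$ along $\zeta_RV$ until $\xi$ is almost unstable. Before doing so, we give all competing excitations enough energy to survive the shift.

### 4.1. Pinning a block

The following lemma is a localised form of Voronoi's criterion [CS]: a lattice vector $\xi$ defines a facet of the Voronoi cell if $\pm\xi$ are the only shortest vectors in its class modulo $2$.

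**Lemma 4.1.** *Let $r_0$ be sufficiently large. For large $L$ there is a form $A_0$, of rank bounded independently of $L$, such that $0\le A_0\le G$, $A_0[\xi]=G[\xi]$ and*
$$(1-10\eta)A_0[m]\ge\langle G\xi,m\rangle+\tfrac1{64}\tag{4.2}$$
*for all $m\in\mathbb Z^\Lambda$ with $m|_{B_{r_0}}\notin\{0,\xi\}$.*

*Proof.* Let $r_1\ge r_0$ be chosen below. Let $P$ be the $G$-orthogonal projection onto the span of $\xi$ and the vectors $G^{-1}\delta_x$, $x\in B_{r_1}$. We set $A_0[v]:=G[Pv]$. For $f$ supported in $B_{r_1}$, the inequality $G[Pv-G^{-1}f]\ge0$ reads
$$A_0[v]\ge2\langle f,v\rangle-G^{-1}[f].\tag{4.3}$$

Put $v:=2m-\xi$. Its entries are odd on the support of $\xi$ and even elsewhere, and $v|_{B_{r_0}}\ne\pm\xi$. We claim that $A_0[v]\ge\beta+\frac14$.

Suppose first that $\|v|_{B_{r_1}}\|^2\ge\|\xi\|^2+8$. We use $G\ge U-\frac74$ and take $f=(U-\frac74)\,v|_{B_{r_1}}$ in (4.3). This gives $A_0[v]\ge(\|\xi\|^2+8)(U-\frac74)\ge\beta+\frac14$.

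Otherwise $v=\pm1$ on the support of $\xi$, and $v$ has at most one further non-zero entry in $B_{r_1}$, equal to $\pm2$. Two possibilities remain.

* There is no further entry in $B_{r_0}$. Then $\xi=p$, and $v':=v|_{B_{r_0}}=\pm(\delta_0+\delta_{e_1})$ has $G_\infty[v']=\beta+4$. We take $f=\zeta_{r_0}(G_\infty*v')$ in (4.3). By Lemma A.1(ii) and (iv), the claim follows if $r_0$ is large.
* There is a further entry in $B_{r_0}$. Then $v':=v|_{B_{r_1}}$ belongs to a finite set which depends only on $r_0$. For the charge, $G_\infty[v']\ge5U-4$. For the dipole, $G_\infty[v']\ge6U-6-2\sqrt2$. Both numbers exceed $\beta+1$. We take $f=\zeta_{r_1}(G_\infty*v')$, and the claim follows if $r_1$ is large.

Since $P\xi=\xi$, we have $A_0[v]=4A_0[m]-4\langle G\xi,m\rangle+G[\xi]$. For large $L$ we have $G[\xi]\le\beta+\frac18\le2U$, and therefore
$$A_0[m]\ge\langle G\xi,m\rangle+\tfrac1{32}.$$
If $A_0[m]\le8U$, then $10\eta A_0[m]<\frac1{64}$ and (4.2) follows. If $A_0[m]>8U$, then $\langle G\xi,m\rangle\le(2UA_0[m])^{1/2}\le\frac12A_0[m]$, and (4.2) follows again. ∎

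### 4.2. An area bound for the exterior

Lowering the potential by one unit on a set $S$ draws an average charge $G^{-1}[\mathbb 1_S]$ into $S$. This is our counterpart of the averaged spectral shift function of [DGHKM]. By Lemma A.1 it is bounded by the area $|\partial S|$, the number of bonds leaving $S$.

**Lemma 4.2.** *Let $r_0$ be sufficiently large and $\rho\ge2r_0$. For large $L$ there is a form $A_1$ with $0\le A_1\le\eta G$ such that*
$$A_1[m]\ge4|\langle\zeta_\rho V,m\rangle|\tag{4.4}$$
*for all $m\in\mathbb Z^\Lambda$ vanishing on $B_{r_0}$, and*
$$\operatorname{Tr}(G^{-1}A_1)\le\begin{cases}C\rho,&j=1,\\ KU^{-1/2}\log\rho,&j=2.\end{cases}\tag{4.5}$$

*Proof.* Let $0<\vartheta\le10^{-2}$ and $r_0\ge2/\vartheta$. Take a Whitney partition of unity $(\chi_i)$ on $\mathbb R^3\setminus\{0\}$ with the following properties. Each $\chi_i$ is supported in a cube with centre $x_i$ and side $s_i:=\vartheta|x_i|$, and $|\nabla\chi_i|\le K/s_i$. The concentric cubes of side $10s_i$ overlap at most $K$ times. We keep only those $i$ whose cube meets $\{r_0<|x|\le\rho\}$.

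By (4.1), the function $f_i:=\chi_i\zeta_\rho V$ has Lipschitz constant at most $\lambda_i:=K\vartheta^{-1}|x_i|^{-j-1}$. Write $f_i=u_i^+-u_i^-$, where
$$u_i^-(x):=\lambda_i\big(3s_i-|x-x_i|_1\big)_+,\qquad u_i^+:=u_i^-+f_i.$$
Along each line parallel to a coordinate axis, both functions are first non-decreasing and then non-increasing. They are therefore non-negative, and for $t>0$ the level sets $S_i^\pm(t):=\{x\in\mathbb Z^3:u_i^\pm(x)>t\}$ meet each such line in an interval. Consequently,
$$|\partial S_i^\pm(t)|\le Ks_i^2.\tag{4.6}$$
We define
$$A_1[m]:=4\sum_{i,\pm}\int_0^\infty a_i^\pm(t)^2\,dt,\qquad a_i^\pm(t):=\langle\mathbb 1_{S_i^\pm(t)},m\rangle.$$
If $m\in\mathbb Z^\Lambda$, then $a_i^\pm(t)$ is an integer, so $a_i^\pm(t)^2\ge|a_i^\pm(t)|$. Since $\int_0^\infty a_i^\pm(t)\,dt=\langle u_i^\pm,m\rangle$, this proves (4.4).

The level sets are empty for $t>K\lambda_is_i$. Lemma A.1 and (4.6) give
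$$\operatorname{Tr}(G^{-1}A_1)=4\sum_{i,\pm}\int_0^\infty G^{-1}[\mathbb 1_{S_i^\pm(t)}]\,dt\le\frac K{\sqrt U}\sum_i\lambda_is_i^3\le\frac{K}{\vartheta\sqrt U}\int_{1\le|x|\le2\rho}\frac{dx}{|x|^{j+1}}.\tag{4.7}$$

It remains to compare $A_1$ with $G$. For $m\in\mathbb R^\Lambda$ let $\psi_i^\pm(x):=\int_0^{u_i^\pm(x)}a_i^\pm(t)\,dt$ and $\psi:=\sum_{i,\pm}\psi_i^\pm$. Then $A_1[m]=4\langle\psi,m\rangle$. The Cauchy–Schwarz inequality on each bond, followed by (4.6), yields
$$\|\nabla\psi_i^\pm\|^2\le2\lambda_i\int_0^\infty a_i^\pm(t)^2\,|\partial S_i^\pm(t)|\,dt\le K\lambda_is_i^2\int_0^\infty a_i^\pm(t)^2\,dt.$$
Here $\lambda_is_i^2\le K\vartheta r_0^{1-j}$. Bounded overlap and Lemma A.1 imply
$$G^{-1}[\psi]\le K\|\nabla\psi\|^2\le K\vartheta r_0^{1-j}A_1[m].$$
As $\langle\psi,m\rangle^2\le G^{-1}[\psi]\,G[m]$, we conclude that $A_1\le K\vartheta r_0^{1-j}G$.

For $j=1$ we choose $\vartheta=\eta/K$. For $j=2$ we choose $\vartheta=10^{-2}$ and require $r_0\ge K/\eta$. In both cases $A_1\le\eta G$, and (4.7) gives (4.5). ∎

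### 4.3. Sweeping the collective coordinate

Fix $r_0$, depending only on $U$, such that both lemmas apply. Let $R_0\le\rho\le R$ with $R_0$ large. For the charge we only consider $\rho=R$. Define
$$f:=\zeta_RV,\qquad v:=\xi-G^{-1}f,$$
so that $G\xi=f+Gv$ and $\langle f,\xi\rangle=\beta$. By Lemma A.1(ii) and (iv), there is $C_2$ such that, for large $L$,
$$G[v]\le\eta\delta,\qquad\text{where }\delta:=C_2R^{1-2j}\le\tfrac1{64}.$$
The rank-one form $A_2[m]:=\delta^{-1}\langle Gv,m\rangle^2$ then satisfies
$$A_2\le\eta G,\qquad|\langle Gv,m\rangle|\le\tfrac14A_2[m]+\delta.\tag{4.8}$$

Set $A:=(1-3\eta)A_0+A_1+A_2$. The eigenvalues of $G^{-1}A$ lie in $[0,1-\eta]$, and all but at most $\operatorname{rank}A_0$ of them are bounded by $2\eta$. Hence (3.2) gives
$$\mathcal I(\tfrac12A)\le C+2\operatorname{Tr}(G^{-1}A_1).\tag{4.9}$$

If $\rho<R$, we must also control $f':=(\zeta_R-\zeta_\rho)V$. Put $u:=G^{-1}f'$. By Lemma A.1(i), the kernel $\Gamma$ of $G_\infty^{-1}$ satisfies
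$$(\Gamma*f')(x)=\tfrac12\sum_z\Gamma(z)\big(f'(x+z)+f'(x-z)-2f'(x)\big).$$
By (4.1), we have $|\nabla^2f'(x)|\le K(\rho+|x|)^{-4}$, and so $\|\Gamma*f'\|_1\le C/\rho$. The vector $u$ is the periodisation of $\Gamma*f'$ plus the constant $L^{-5}\sum_xf'(x)$. For large $L$ this shows
$$\|u\|_1\le\nu:=C/\rho.$$

Let $b_x^\pm(m):=(\pm(Gm)_x-\varepsilon)_+$. Translation invariance and the symmetry $\Phi\mapsto-\Phi$ give $\mathcal I(b_x^\pm)=M(\varepsilon)$. We have $\langle f',m\rangle=\langle u,Gm\rangle$, and this vanishes unless $m|_{B_R}\ne0$. For $m\in\mathbb Z^\Lambda$ it follows that
$$|\langle f',m\rangle|\le b'(m):=\sum_x|u_x|\big(b_x^+(m)+b_x^-(m)\big)+\varepsilon\nu\|m|_{B_R}\|^2.\tag{4.10}$$
If $\rho=R$, we set $b':=0$ instead. In either case, let
$$b:=\tfrac12(1-\eta)A+b'.$$

For $\rho<R$, the function $b$ is a combination of $\frac12A$, of the $b_x^\pm$, and of $\frac12A_3$, where $A_3[m]:=4\varepsilon\nu\eta^{-1}\|m|_{B_R}\|^2$. The respective weights are $1-\eta$, $|u_x|$ and $\eta/2$. If $R_0$ is large, they add up to at most one, and $A_3\le G/2$. Lemma 3.1 and (4.9) then yield
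$$\mathcal I(b)\le C+2\operatorname{Tr}(G^{-1}A_1)+C\,\frac{M(\varepsilon)+\varepsilon R^3}{\rho}.\tag{4.11}$$
For $\rho=R$ the same bound holds without the last term.

Now let $\Phi\in\mathcal V_b$, that is, $E\ge b$. Then $E(\pm\xi)\ge\frac12(1-4\eta)G[\xi]$, while $E(\xi)+E(-\xi)=G[\xi]$. For large $L$, the number $s^*(\Phi):=E(\xi)/\beta$ therefore satisfies $|2s^*-1|\le5\eta$. We claim that
$$\Phi-sf\in\mathcal V\qquad\text{whenever }\delta\le s^*-s\le2\delta.\tag{4.12}$$
To prove this, we show that $E'(m):=E(m)-s\langle f,m\rangle$ is non-negative on $\mathbb Z^\Lambda$. Note that $0\le s\le\frac12(1+5\eta)$ and
$$\delta\le E'(\xi)=(s^*-s)\beta<4U\delta.\tag{4.13}$$

Suppose that $m$ vanishes on $B_{r_0}$. By (4.4) and (4.10),
$$E(m)\ge|\langle f,m\rangle|+\tfrac14A_2[m].$$
Thus $E'(m)\ge0$. Moreover, by (2.1), (4.8) and (4.13),
$$E'(\xi+m)=E'(\xi)+E(m)+(1-s)\langle f,m\rangle+\langle Gv,m\rangle\ge E'(\xi)-\delta\ge0.$$

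The remaining case is $m|_{B_{r_0}}\notin\{0,\xi\}$. Using $f=G\xi-Gv$, (4.2), (4.8) and $\delta\le\frac1{64}$, we find
$$s\langle f,m\rangle\le s(1-10\eta)A_0[m]+\tfrac14A_2[m]\le\tfrac12(1-4\eta)A_0[m]+\tfrac14A_2[m]\le E(m).$$
This proves (4.12).

For $s\in[0,1]$ let $\mathcal W_s:=\{\Phi\in\mathcal V_b:\delta\le s^*(\Phi)-s\le2\delta\}$. By (4.12) and (4.13), the translate $\mathcal W_s-sf$ lies in the part of $\mathcal V$ where $E(\xi)<4U\delta$. Integrating over $s$ and applying Fubini's theorem, we obtain
$$\mathbb P\big(E(\xi)<4U\delta\big)\ge\int_0^1\frac{|\mathcal W_s|}{|\mathcal V|}\,ds=\delta\,\frac{|\mathcal V_b|}{|\mathcal V|}=\delta\,e^{-\mathcal I(b)}.$$
Finally, insert (4.11) and (4.5). The choice $\rho=R$ gives (2.3) and (2.4), and general $\rho$ gives (2.5). ∎

## Appendix A. A priori bounds: the lattice Coulomb kernel

Let $\gamma:=1/\hat G$ on $[-\pi,\pi]^d$, and let $\Gamma$ be the convolution kernel on $\mathbb Z^d$ with symbol $\gamma$.

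**Lemma A.1.** *Assume (G).*

*(i) We have $\hat G\ge U-\frac74$. The function $\gamma$ is continuous, and $\gamma(k)\le K\min\{|k|^{d-1},U^{-1}\}$. For $d=3$, the kernel $\Gamma$ is even, has sum zero and decays faster than every power.*

*(ii) As $L\to\infty$, the matrix elements of $G$ and $G^{-1}$ converge to those of $G_\infty$ and $\Gamma$. For large $L$, all $f$ supported in a given finite set satisfy $G^{-1}[f]\le2\Gamma[f]$.*

*(iii) Let $f$ be finitely supported and $S$ finite. If $d=2$, then $\Gamma[f]\le K\|f\|\|\nabla f\|$. If $d=3$, then*
$$\Gamma[f]\le K\|\nabla f\|^2,\qquad\Gamma[\mathbb 1_S]\le KU^{-1/2}|\partial S|.$$

*(iv) Let $d=3$, let $v$ be finitely supported, and put $f:=\zeta_R(G_\infty*v)$. As $R\to\infty$,*
$$G_\infty[v]-2\langle f,v\rangle+\Gamma[f]=O(R^{-1}).$$
*If $\sum_xv_x=0$, the right-hand side improves to $O(R^{-3})$.*

*Proof.* (i) Let $\theta_t(k):=\sum_{n\in\mathbb Z}e^{-t^2n^2-ink}>0$. From $|x|^{-1}=2\pi^{-1/2}\int_0^\infty e^{-t^2|x|^2}dt$ we get
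$$\hat G(k)=U+\frac2{\sqrt\pi}\int_0^\infty\Big(\prod_{i=1}^d\theta_t(k_i)-1\Big)\,dt.$$
By Jacobi's triple product, $\theta_t$ is minimal at $\pi$. Hence $\hat G$ is minimal at $(\pi,\dots,\pi)$, as in Born's problem [BK]. The minimum is $U$ minus the Madelung constant, which equals $1.6155\ldots$ for $d=2$ and $1.7475\ldots$ for $d=3$ [BGMWZ].

Poisson summation for $t\le1$ shows that $\hat G$ is smooth away from the origin. Near the origin it differs by a smooth function from $2\pi/|k|$ if $d=2$, and from $4\pi/|k|^2$ if $d=3$. Applying this at $U=2$ gives $\hat G(k)\ge(U+|k|^{1-d})/K$ for all $U\ge2$. For $d=3$ it also shows that $\gamma$ is smooth and even, with $\gamma(0)=0$.

(ii) The matrix elements are Riemann sums. The singularity of $\hat G$ is of the integrable type $|k|^{1-d}$, and the zero mode contributes $O(1/L)$. The last assertion follows because $\Gamma$ is positive definite on the functions supported in a given finite set.

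(iii) The bounds on $\Gamma[f]$ follow from (i) and Plancherel's theorem. For the area bound, let $N:=\lceil\sqrt U\rceil$. For $|\theta|\le\pi$ we have
$$\min\{1,N^2\theta^2\}\le\frac KN\sum_{l=1}^N|e^{il\theta}-1|^2.$$
This is termwise for $N|\theta|\le\pi$, and otherwise follows from $\sum_{l=1}^N\cos l\theta\le\pi/(2|\theta|)$. Together with (i), it yields
$$\Gamma[\mathbb 1_S]\le\frac K{UN}\sum_{i=1}^3\sum_{l=1}^N\|\mathbb 1_S(\cdot+le_i)-\mathbb 1_S\|^2\le\frac{KN}U\,|\partial S|.$$

(iv) The left-hand side equals $(2\pi)^{-3}\int\gamma\,|\hat G\hat v-\hat f|^2\,dk$. By (i), this is at most $K\|\nabla((1-\zeta_R)(G_\infty*v))\|^2$. The gradient vanishes for $|x|<R/2-1$. It is $O(|x|^{-2})$ in general, and $O(|x|^{-3})$ if $v$ has sum zero. ∎
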